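\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{The Birkhoff--Mal'cev problem by way of semi-closed theories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\T}{{\mathcal T}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\Con}{\operatorname{Con}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\app}{{\bf app}}
\newcommand{\res}{{\bf res}}
\newcommand{\inc}{{\bf in}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\pf}{\noindent{\bf Proof} }
\newcommand{\done}{\hfill$\Box$\par\medskip}

\begin{document}
\maketitle
\begin{abstract}
Birkhoff and Mal'cev asked for a description of the lattices of equational
theories. I show that there is no intrinsic one: among algebraic lattices
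with countably many compact elements they form a complete analytic set.
The hardness appears already for countable lattices with the ascending chain
condition and for theories of finite type. The proof rests on a
representation theorem, which comes from a local form of the semi-closed
structure used by Hyland to describe the lambda calculus.
\end{abstract}

\section{Introduction}

The equational theories extending a given one form an algebraic lattice with
compact top, dual to the lattice of subvarieties of a variety.
Birkhoff \cite{Bir46} and Mal'cev \cite{Mal68} asked which lattices arise in
this way. I call them {\em representable}. Two neighbouring questions have
simple answers: every algebraic lattice is a congruence lattice \cite{GS63},
and every one with countably many compact elements is an interval in a
representable lattice \cite{Jez76}. But Lampe \cite{Lam86}, using an
observation of McKenzie's \cite{McK83}, found a law which holds in all
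representable lattices and not in all finite ones. Stronger laws followed
\cite{Ern88,Lam91}. In the other direction Je\v{z}ek, Pudl\'ak and T\r{u}ma
\cite{JPT90} represented a class generated from certain distributive
lattices, and Pigozzi and Tardos \cite{PT99} represented every algebraic
lattice whose top is completely join-irreducible. The known necessary and
sufficient conditions are of another kind. Nurakunov \cite{Nur08}, building
on Newrly \cite{New93}, and later Bucciarelli and Salibra \cite{BS20}
identify the representable lattices with the congruence lattices of certain
algebras which encode theories. These conditions ask that a further
structure exist. A condition on the lattice itself has not been found.
There is a survey in Appendix III of \cite{AN11}.

I show here that no such condition exists. From a tree $\tau$ on the natural
numbers I compute a countable lattice $L_\tau$ with the ascending chain
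condition. If $\tau$ has an infinite branch then $L_\tau$ is represented by
a theory with finitely many operation symbols. Otherwise it is not
represented by any theory. It follows that representability is complete
analytic. So it cannot be expressed by first order axioms, by a sentence of
$L_{\omega_1\omega}$, by a countable list of forbidden sublattices or by any
universal second order sentence. The existential quantifier over structures
in \cite{Nur08} and \cite{BS20} cannot be removed. This is the usual precise
sense in which a classification problem has a negative answer; compare
\cite{DM08}.

The harder part is to construct theories with exactly the intended
extensions, and the idea for that comes from Hyland's account of the
$\lambda$-calculus \cite{Hyl17}. He takes an interpretation of the calculus
to be a semi-closed algebraic theory. In such a theory the operations of any
arity form a retract of the constants, and his Fundamental Theorem says that
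the theory is determined by its algebra of constants. Congruence lattices of
algebras are things we know how to control. Hyland's theorem does not apply
as it stands, since equational deduction need not respect
$\lambda$-abstraction. So I ask that abstraction be effected by substituting
suitable constants. That can be arranged for finitely many operations at a
time, which is enough. The outcome is the Representation Theorem
\ref{representation}.

Other ingredients are borrowed too. Distances with values in a semilattice,
and the adjunction of paths to witness joins, belong to the proofs of the
classical representation theorems \cite{Jon53,GS63,Pud76}. My obstruction to
representability is extracted from the argument of McKenzie and Lampe.
Descriptive set theory has recently been used to count the theories in an
interval \cite{ABT26}, but that concerns the inside of one lattice and not
the class of them. I do not treat the companion problem for quasivarieties,
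and I leave open whether representability of finite lattices is decidable.

\section{Algebraic theories}

\subsection{Congruences of a theory}

As in \cite{Hyl17} an {\em algebraic theory} $\T$ is an abstract clone. It
has sets $\T(n)$ of $n$-ary operations for $n \geq 0$, with projections and
composition. It is {\em of finite type} if finitely many operations generate
it. A {\em congruence} of $\T$ is a family of equivalence relations on the
$\T(n)$ compatible with composition. If $\T$ is presented by a signature and
equations, then its congruences are the equational theories extending the
given one. So a lattice is representable just when it is isomorphic to the
lattice $\Con \T$ of congruences of some $\T$. Joins in $\Con \T$ are joins
of equivalence relations.

Call a map $\phi$ from a lattice to itself a {\em shrinking} if it preserves
binary joins and $\phi(x) \leq x$ for all $x$.

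\begin{proposition}\label{contraction}
Suppose that $a \vee b = 1$ in a representable lattice. Then there are
shrinkings $\phi_0, \dots, \phi_n$, with $\phi_0$ constantly $0$ and
$\phi_n$ the identity, and elements $c_1, \dots, c_n \in \{a,b\}$, such that
\[
\phi_k(x) \leq \phi_{k-1}(x) \vee c_k
\qquad \mbox{for all $x$ and $1 \leq k \leq n$.}
\]
\end{proposition}
\pf Let the lattice be $\Con \T$. There is a sequence $e_0, \dots, e_n$ in
$\T(2)$ from the first projection to the second, with $e_{k-1}$ and $e_k$
related by some $c_k \in \{a,b\}$. Let $\phi_k(\Theta)$ be the congruence
generated by the pairs $(e_k(z,s), e_k(z,t))$, where $z,s,t$ have the same
arity and $s \mathrel\Theta t$. Clearly $\phi_k(\Theta) \leq \Theta$,
$\phi_0(\Theta) = 0$ and $\phi_n(\Theta) = \Theta$. The map $\phi_k$ is
monotone. It preserves joins because we can apply $e_k(z,-)$ to each link of
a chain from $s$ to $t$. Finally the sequence
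\[
e_k(z,s), \quad e_{k-1}(z,s), \quad e_{k-1}(z,t), \quad e_k(z,t)
\]
puts each generating pair of $\phi_k(\Theta)$ in
$\phi_{k-1}(\Theta) \vee c_k$. \done

\subsection{Sorts and retracts}

It is convenient to allow finitely many sorts. Then a theory has sets
$\T(\Gamma;l)$ of operations, where $\Gamma$ lists the sorts of the
variables and $l$ is the sort of the value. Congruences and finite type are
defined as before. The familiar invariance under retracts, used in
\cite[Section 3.5]{Hyl17}, shows that we get no new lattices.

\begin{proposition}\label{sorts}
Suppose that $\T$ has finitely many sorts, each with a constant. Let $U$ be
the product of the sorts and $\U$ the one-sorted theory of maps $U^n \to U$.
Then $\Con \T \cong \Con \U$. If $\T$ is of finite type then so is $\U$.
\end{proposition}
\pf Regard $\T$ as a category whose objects are finite products of sorts.
Congruences extend componentwise to all maps. As there are constants, every
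object $X$ is a retract of a power of $U$. Choose a section $s_X$ and a
retraction $r_X$, taking identities when $X$ is such a power. For
$f: X \to Y$ put $\bar f = s_Y f r_X$, so that $f = r_Y \bar f s_X$.
A congruence of $\T$ relates $f$ and $g$ just when it relates $\bar f$ and
$\bar g$, so restriction to $\U$ is an order embedding. The same rule
extends any congruence of $\U$ to $\T$. The extension respects composition
since $\overline{gf} = \bar g \bar f$. It respects pairing since
$\overline{\langle f_1,f_2 \rangle}$ is $\langle \bar f_1,\bar f_2 \rangle$
followed by $s_{Y_1 \times Y_2}(r_{Y_1} \times r_{Y_2})$, a fixed map
between powers of $U$.

For each generator $f \in \T(i_1, \dots, i_n;l)$ take the operation of $\U$
whose $l$th component is $f(u^1_{i_1}, \dots, u^n_{i_n})$ and whose other
components are constant. By induction on terms, every map of $\T$ from a
power of $U$ to the sort $l$ is the $l$th component of a composite of these
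operations and projections. So they generate $\U$ together with one more
operation, which has an argument for each sort $l$ and takes its $l$th
component from that argument. \done

\subsection{Locally semi-closed theories}\label{local}

Let $\T$ be a theory with constants of every sort, and let $A$ be its
algebra of constants. Every congruence of $\T$ restricts to a congruence of
$A$. For $\theta \in \Con A$, write $\theta^\flat$ for the congruence of
$\T$ which it generates. Write $p \mathrel{\theta^\sharp} q$ when
$p(v) \mathrel\theta q(v)$ for all tuples $v$ of constants. Then
$\theta^\sharp$ is a congruence of $\T$ restricting to $\theta$. Hence
$\theta^\flat \leq \theta^\sharp$, and $\theta^\flat$ also restricts to
$\theta$.

In a semi-closed theory there are maps $\lambda : \T(n) \to \T(0)$ and
$\rho : \T(0) \to \T(n)$ with $\rho\lambda p = p$
\cite[Section 3.1]{Hyl17}. Since $\rho$ is iterated application, it carries
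$\theta$ into $\theta^\flat$. I keep these two properties and require
$\lambda$ to be a substitution, so that every congruence respects it. Now
substituting $\xi$ for $x$ does not distinguish $x$ from $\xi$, so the
requirement can only be local.

\begin{definition}
The theory $\T$ is {\em locally semi-closed} if for every finite
$F \subseteq \T(\Gamma;l)$ there is a tuple $\xi$ of constants with the
following property. Writing $\lambda p = p(\xi)$, there is a map
$\rho : \lambda F \to \T(\Gamma;l)$ such that $\rho\lambda p = p$ for
$p \in F$, and such that $b \mathrel\theta c$ implies
$\rho b \mathrel{\theta^\flat} \rho c$ for all $b,c \in \lambda F$ and
$\theta \in \Con A$.
\end{definition}

Here is the part of the Fundamental Theorem which survives.

\begin{proposition}\label{fundamental}
If $\T$ is locally semi-closed then restriction to the constants is an
isomorphism $\Con \T \cong \Con A$.
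\end{proposition}
\pf Suppose that $\Theta$ restricts to $\theta$ and that
$p \mathrel\Theta q$. Take $F = \{p,q\}$. Substitution gives
$\lambda p \mathrel\theta \lambda q$, and applying $\rho$ gives
$p \mathrel{\theta^\flat} q$. Thus $\Theta = \theta^\flat$. So restriction
and $\theta \mapsto \theta^\flat$ are inverse monotone maps. \done

\section{Representation}

\subsection{Local covers and spaces}

An algebraic lattice is the lattice $\Id S$ of ideals of its
join-semilattice $S$ of compact elements. Recall that an element is
{\em join-irreducible} if it is not $0$ and is not the join of two smaller
elements.

\begin{definition}
Let $S$ be a join-semilattice with $0$ and $1$. A {\em local cover} of $S$
is a family of maps $\pi_i : S \to S$ preserving finite joins, indexed by a
finite non-empty meet-semilattice $I$, such that
\[
\pi_i \pi_j = \pi_{i \wedge j}, \qquad
\bigvee_{i \in I} \pi_i \alpha = \alpha \quad (\alpha \in S),
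\]
and such that each $1_i = \pi_i 1$ is join-irreducible.
\end{definition}

For the whole of this section fix a countable $S$ with a local cover. The
image $S_i$ of $\pi_i$ is closed under joins and has top $1_i$. For
$k \leq i$ we have $S_k \subseteq S_i$ and $\pi_k 1_i = 1_k \leq 1_i$. The
elements of $I$ will be our sorts. By a {\em distance} I mean a symmetric
function $d$ with $d(x,x) = 0$ and $d(x,z) \leq d(x,y) \vee d(y,z)$.
Distinct points may be at distance $0$.

\begin{definition}
A {\em space} is a set $X = \bigcup_{i \in I} X_i$ with distances
$d_i : X_i \times X_i \to S_i$, such that for $k \leq i$ we have
$X_i \subseteq X_k$ and $d_k = \pi_k d_i$ on $X_i$. The points of $X_i$ are
said to {\em have sort} $i$. An {\em embedding} $f : X \to Y$ is a function
with $f(X_i) \subseteq Y_i$ and $d_i(fx,fy) = d_i(x,y)$ for all $i$ and all
$x,y \in X_i$.
\end{definition}

Note that a point may have several sorts. From a space $X$ we get two
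further kinds of space on the same set. The space $X|_i$ agrees with $X$ in
the sorts $l \leq i$ and has no points of any other sort. The space
$X^{[k]}$ has in sort $l$ the set $X_{l \wedge k}$ with the distance
$d_{l \wedge k}$. It is a space because
$\pi_{l'} d_{l \wedge k} = \pi_{l' \wedge k} d_{l \wedge k}
= d_{l' \wedge k}$ for $l' \leq l$.

\subsection{Gluing}

One cannot amalgamate spaces over arbitrary subspaces without disturbing
distances. I use the following notion, taken from metric geometry
\cite{DS87}.

\begin{definition}
A subspace $D$ of $Z$ is {\em gated} if there is a function
$z \mapsto z^\circ$ from $Z$ to $D$, fixing $D$ pointwise and taking each
$Z_i$ into $D_i$, such that
\[
d_i(z,y) = d_i(z,z^\circ) \vee d_i(z^\circ,y)
\qquad (z \in Z_i, \ y \in D_i).
\]
\end{definition}

Composing gates shows that a gated subspace of a gated subspace is gated.
If $D$ is gated in $Z$, then $D|_i$ is gated in $Z|_i$ and $D^{[k]}$ in
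$Z^{[k]}$. Suppose that $X$ has a point $o$ of every sort. Then $\{o\}$ is
gated. We can also adjoin a {\em fresh point of sort $i$}, which has exactly
the sorts $l \leq i$ and in sort $l$ is at distance $1_l$ from all other
points. The space $X$ is gated in the result, with $o$ as the gate.

\begin{lemma}\label{gluing}
Suppose that $D$ is gated in $Z$ and that $f : D \to X$ is an embedding.
Then the disjoint union $X' = X + (Z \setminus D)$ can be made a space, with
$X$ as a gated subspace, so that $f$ extended by the identity on
$Z \setminus D$ is an embedding $Z \to X'$. A new point $z$ has the sorts
which it had in $Z$, and its gate is $f(z^\circ)$.
\end{lemma}
\pf Keep the distances within $X$ and within $Z \setminus D$. For $z$ new
and $x \in X$ put, in each sort,
\[
d(z,x) = d(z,z^\circ) \vee d(fz^\circ,x).
\]
This is compatible with the $\pi_k$ as they preserve joins. Taking $x = fy$
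shows that the extension of $f$ preserves distances, and the claim about
gates is clear. The triangle inequalities for one new point and two old
ones follow at once from those of $X$. For new points $z,z'$ and an old
point $x$ we have
\[
d(z,z') \leq d(z,z^\circ) \vee d(fz^\circ,fz'^\circ) \vee d(z'^\circ,z')
\leq d(z,x) \vee d(x,z')
\]
and
\begin{align*}
d(z,x) & \leq d(z,z^\circ) \vee d(z^\circ,z'^\circ) \vee d(fz'^\circ,x)
 = d(z,z'^\circ) \vee d(fz'^\circ,x) \\
& \leq d(z,z') \vee d(z',z'^\circ) \vee d(fz'^\circ,x)
 = d(z,z') \vee d(z',x),
\end{align*}
as required. \done

Next comes the adjunction of paths, in the manner of \cite{Pud76}.

\begin{lemma}\label{paths}
Let $r \geq 1$, and let $u,v,b_1,c_1, \dots, b_r,c_r \in X_i$ satisfy
$d_i(u,v) \leq \bigvee_m d_i(b_m,c_m)$. Continue the $b_m$ and $c_m$
periodically up to $m = 4r$. Then $X$ is gated in a space $X'$ with
embeddings $g_1, \dots, g_{4r} : X|_i \to X'$ such that each of the pairs
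\[
(u, g_1b_1), \quad (g_1c_1, g_2b_2), \quad \dots, \quad (g_{4r}c_{4r}, v)
\]
is at distance $0$ in sort $i$. If $X$ is countable then so is $X'$.
\end{lemma}
\pf Let $X'$ be the disjoint union of $X$ and $4r$ copies of $X|_i$, with
inclusions $g_m$. Arrange these pieces in a circle. The $m$th copy has
entrance $g_mb_m$ and exit $g_mc_m$, while $X$ has entrance $v$ and exit
$u$. Divide the copies into four blocks of $r$ consecutive pieces. Distances
within a piece are kept, and nothing is added in the sorts $l \not\leq i$.

Fix $l \leq i$. The {\em width} of a piece is the distance from its entrance
to its exit. The widths in any one block have join
$\delta = \bigvee_m d_l(b_m,c_m)$. Applying $\pi_l$ to the hypothesis shows
that the width of $X$ is at most $\delta$. Between points $z,z'$ of
different pieces there are two routes round the circle. The length of the
forward route is the join of the distance from $z$ to the exit of its piece,
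the widths of the pieces passed, and the distance to $z'$ from the entrance
of its piece. The length of the backward route is defined symmetrically.
Since all widths are at most $\delta$, the two lengths have the same join
with $\delta$. Take any block containing neither point. The route through it
has length at least $\delta$, and so is at least as long as the route
avoiding it. Thus the lengths are comparable. Let $d_l(z,z')$ be the
smaller. We have seen that it is the length of the route avoiding any block
which misses both points.

Any three points miss some block. So their distances are computed along the
line formed by the remaining pieces. Joining spaces in a line at single
points gives a distance, and the triangle inequality follows. The choice of
route does not depend on $l$, so the $d_l$ are compatible with the $\pi_k$.
Avoiding the last block shows that $u$ is a gate for the points of the first
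two blocks. Avoiding the first shows that $v$ is a gate for the others.
Finally each of the displayed pairs has a route of length $0$. \done

\subsection{An algebra with application}\label{algebra}

I now build an algebra in which embeddings have names and are invoked by
application. For $e,e' \in X_i$ write $e \sim_i e'$ when
$d_i(e,e') \neq 1_i$. This is an equivalence relation because $1_i$ is
join-irreducible. A {\em name of sort $i$} is a pair $(e,f)$ of points of
$X_i$, labelled by $i$. Two names are {\em equivalent} if they have the same
sort $i$ and their components are related by $\sim_i$.

A {\em stage} consists of the following data.
\begin{itemize}
\item A countable space $X$ with a point $o$ of every sort.
\item For each $k \in I$ an embedding $\iota_k : D^{[k]} \to X$, where $D$
is a gated subspace of $X$ depending on $k$.
\item A {\em dictionary}, that is, a finite list of inequivalent names each
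with a meaning. The meaning of a name of sort $i$ is either the identity, or
a constant function with value in $X_i$, or an embedding $D|_i \to X$ for
some gated subspace $D$.
\end{itemize}
A name equivalent to an entry of the dictionary has the meaning of that
entry. We shall pass from one stage to the next by enlarging $X$ to a space
in which it is gated, extending embeddings and adding entries. The domains
of the embeddings then remain gated, and inequivalent names remain
inequivalent.

Each stage gives a partial interpretation of the following finite signature
with sorts $I$.
\[
\begin{array}{lll}
o & \mbox{a constant of each sort} & \mbox{the point $o$} \\
\res_{lk} & l \to k, \mbox{ for } k \leq l & x \mapsto x \\
\inc_{kl} & l \wedge k \to l & x \mapsto \iota_k x \\
\app_{il} & i \times i \times l \to l, \mbox{ for } l \leq i \quad &
(e,f,x) \mapsto gx
\end{array}
\]
In the last line $g$ is the meaning of the name $(e,f)$ of sort $i$.

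The first stage has a point $o_\alpha$ of every sort for each
$\alpha \in S$, with $d_i(o_\alpha,o_\beta) = \pi_i(\alpha \vee \beta)$ for
$\alpha \neq \beta$. Put $o = o_0$. Each $\iota_k$ has domain $\{o\}$ and
takes $o$ to $o_1$. The dictionary is empty.

Two kinds of {\em free step} serve to make the operations defined.
\begin{itemize}
\item[(F1)] Given a name of sort $i$ with no meaning, adjoin a fresh point
$z$ of sort $i$. Enter the name with meaning the embedding of $\{o\}|_i$
which takes $o$ to $z$.
\item[(F2)] Extend one of the embeddings, either some $\iota_k$ or a
meaning, to all the current points. This is Lemma \ref{gluing} with
$Z = X^{[k]}$ or $Z = X|_i$.
\end{itemize}
Any term at any arguments acquires a value after finitely many free steps.
Embeddings will be extended only by (F2). Now $o_1$ is at distance $1_l$
from $o$ in every sort $l$, and a new value of $\iota_k$ has an old value as
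its gate. So $d_l(\iota_k x, o) = 1_l$ for all $x \in X_{l \wedge k}$ in the
domain of $\iota_k$. As $\iota_i$ preserves $d_i$, it follows that no two of
the points $\iota_i^m o$ are related by $\sim_i$.

There are five kinds of task, each of which can be performed at any stage
containing the points concerned.
\begin{itemize}
\item[(T1)] Given a basic operation and arguments, evaluate it by free
steps.
\item[(T2)] Given $w \in X_i$, evaluate the $\iota_i^m o$ by (F2) until one
is found for which the name $(\iota_i^m o, \iota_i^m o)$ of sort $i$ has no
meaning. This happens since the dictionary is finite. Let that name mean the
constant $w$.
\item[(T3)] Given $b,c \in X_i$ with $d_i(b,c) = 1_i$, adjoin a fresh point
$e$ of sort $i$. Let $(e,b)$ mean the identity and $(e,c)$ the constant $o$.
\item[(T4)] Given data as in Lemma \ref{paths}, apply the lemma. Then adjoin
fresh points $e_1, \dots, e_{4r}$ of sort $i$ and let $(e_m,e_m)$ mean
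$g_m$.
\item[(T5)] Given a finite set $F$ of terms in variables $x_1, \dots, x_n$,
adjoin fresh points $\xi_1, \dots, \xi_n$ of the sorts of the variables.
Then evaluate the terms of $F$ at $\xi$, using only free steps.
\end{itemize}
Each stage gives rise to countably many tasks. So there is a sequence of
stages in which every task is performed, each being finished before the next
is begun. In the union $X$ of this sequence all the operations are total.

Every basic operation $t$ satisfies
\begin{equation}\label{nonexp}
d(t(x_1, \dots, x_n), t(y_1, \dots, y_n)) \leq \bigvee_j d(x_j,y_j),
\end{equation}
with distances taken in the appropriate sorts. For $\res$ and $\inc$ this is
clear. For $\app_{il}$, if the two names are equivalent then we apply the
same meaning to both arguments, and no meaning increases distances. If they
are not, then the right hand side is at least $1_i \geq 1_l$.

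So the operations pass to the sets $A_i$ obtained from $X_i$ by identifying
points at distance $0$. Let $A$ be the resulting algebra, and $\T$ the
theory of its term operations. It is of finite type. By (T2) every element
of $A$ is the value of a closed term, so $A$ is the algebra of constants of
$\T$.

\subsection{Congruences of the algebra}

For an ideal $J$ of $S$, let $\theta_J$ relate $b,c \in A_i$ when
$d_i(b,c) \in J$. By (\ref{nonexp}) this is a congruence of $A$.

\begin{proposition}\label{conA}
The map $J \mapsto \theta_J$ is an isomorphism $\Id S \cong \Con A$.
\end{proposition}
\pf Since $\alpha = \bigvee_i \pi_i \alpha$, we have $\alpha \in J$ just
when $\theta_J$ relates $o$ and $o_\alpha$ in every sort. So the map is an
order embedding.

Given $\theta \in \Con A$, let $J$ be the ideal generated by the distances
of the pairs in $\theta$. Then $\theta \leq \theta_J$. Conversely suppose
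that $u,v \in A_i$ and $d_i(u,v) \in J$. Then $d_i(u,v)$ is below a finite
join of distances $d_j(b,c)$ with $b \mathrel\theta c$, in various sorts
$j$. Applying $\pi_i$, it is below the join of the $\pi_i d_j(b,c)$. The
operation $\inc_{ji}\res_{j,i \wedge j}$ takes such a pair $(b,c)$ to a pair
of sort $i$ in $\theta$ at distance
$d_{i \wedge j}(b,c) = \pi_i d_j(b,c)$. So we have data as in Lemma
\ref{paths} with $b_m \mathrel\theta c_m$ for all $m$. By (T4) the
embeddings $g_m$ of that lemma are given by $\app_{ii}(e_m,e_m,-)$. Hence
$g_mb_m \mathrel\theta g_mc_m$ for all $m$, and so $u \mathrel\theta v$.
\done

\subsection{The Representation Theorem}

It remains to produce the local retractions. The section $\lambda$ is
evaluation at the fresh points of (T5). The retraction $\rho$ reads each
point created by that task as the term which created it.

\begin{proposition}\label{semiclosed}
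The theory $\T$ is locally semi-closed.
\end{proposition}
\pf For $\alpha \in S$ write $\equiv_\alpha$ for $\theta_J^\flat$, where $J$
is the principal ideal of $\alpha$. These congruences of $\T$ increase with
$\alpha$. We need two facts about them.
\begin{itemize}
\item[(a)] If $p \equiv_\alpha q$ then $d(p(v),q(v)) \leq \alpha$ for all
$v$. This is the inclusion $\theta^\flat \leq \theta^\sharp$ of Section
\ref{local}. In particular $\equiv_0$ is equality.
\item[(b)] Any two operations in $\T(\Gamma;l)$ are related by
$\equiv_{1_l}$. For (T3), applied to $o$ and $o_1$ in sort $l$, gives $e$
with $p = \app_{ll}(e,o,p) \equiv_{1_l} \app_{ll}(e,o_1,p) = o$.
\end{itemize}

Let $F$ be a finite set of terms of one sort, in variables
$x_1, \dots, x_n$ whose sorts are listed by $\Gamma$. Let $Y$ be the stage
at which its task (T5) begins. Following the steps of that task, I assign to
each point $z$ and each sort $l$ of $z$ an operation
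$\rho_l z \in \T(\Gamma;l)$. For an embedding $g$ write $\hat g$ for the
corresponding operation with values of sort $l$. That is, $\hat g$ is
$\inc_{kl}$ if $g = \iota_k$, and is $\app_{il}(\rho_i e, \rho_i f, -)$ if
$g$ is the meaning of the dictionary entry $(e,f)$ of sort $i$. The
following conditions are to hold after every step, in all sorts in which
they make sense.
\begin{itemize}
\item[(i)] $\rho_l z \equiv_\alpha \rho_l z'$, where $\alpha = d_l(z,z')$.
\item[(ii)] $\res_{lk}(\rho_l z) = \rho_k z$.
\item[(iii)] $\rho(gy) = \hat g(\rho y)$ for each embedding $g$ and each $y$
in its current domain.
\end{itemize}

For $z \in Y$ let $\rho_l z$ be the constant $z$. Then (i) holds by the
definition of $\equiv_\alpha$, and (ii) and (iii) are true equations between
elements of $A$. Let $\rho_l \xi_j$ be the variable $x_j$ restricted to sort
$l$. Then (ii) is clear, and (i) follows from (b) as $\xi_j$ is fresh.

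A point created by a free step has the form $gy$, and we define $\rho(gy)$
by (iii). Condition (ii) persists because $\res$ commutes with $\inc$, and
with $\app$ in its last argument: indeed the same function underlies these
operations in every sort. In a step (F1) the new point is fresh, so (i)
follows from (b). Consider a step (F2). For any $y,y'$ in the new domain of
$g$, condition (i) for $y,y'$ is already known. Applying $\hat g$ gives it
for $gy,gy'$, since $g$ preserves distances. This deals with two new points.
For a new point $gy$ and an old point $z$, Lemma \ref{gluing} gives
\[
d(gy,z) = d(gy,gy^\circ) \vee d(gy^\circ,z).
\]
We have just proved (i) for the first pair on the right, and the second pair
is old. So (i) holds for $gy,z$ by transitivity.

At the end of the task I claim that $\rho(t(\xi)) = t$ in $\T$ for every
subterm $t$ of a term of $F$. The proof is by induction on $t$. Variables
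and $o$ are immediate, and $\res$ and $\inc$ are covered by (ii) and (iii).
Suppose that $t = \app_{il}(t_1,t_2,t_3)$, and let $(e,f)$ be the dictionary
entry equivalent to $(t_1(\xi),t_2(\xi))$. By induction and (i) we have
$t_1 \equiv_\alpha \rho_i e$ for some $\alpha < 1_i$. By (a) it follows that
$t_1(v) \sim_i (\rho_i e)(v)$ for {\em all} $v$. The same holds for $t_2$
and $\rho_i f$. Equivalent names have the same meaning, so
\[
t = \app_{il}(\rho_i e, \rho_i f, t_3)
\]
as operations on $A$. If $(e,f)$ means an embedding, the claim now follows
from (iii) and induction. Otherwise it means the identity or a constant $w$.
Free steps make no such entries, so the entry was present at the stage $Y$.
Then $\rho_i e$ and $\rho_i f$ are the constants $e$ and $f$. In the first
case $t = t_3$ and $t(\xi) = t_3(\xi)$. In the second $t$ is the constant
$w \in Y$ and $t(\xi) = w$. Either way the claim holds.

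By (i) with $\alpha = 0$, the map $\rho$ is well defined on the set
$\lambda F$ of elements of $A$, and the claim says that $\rho\lambda p = p$.
Finally suppose that $b,c \in \lambda F$ are related by a congruence
$\theta$. By Proposition \ref{conA} we have $\theta = \theta_J$ for an ideal
$J$ containing $d(b,c)$. So (i) gives
$\rho b \mathrel{\theta^\flat} \rho c$. \done

Propositions \ref{sorts}, \ref{fundamental}, \ref{conA} and
\ref{semiclosed} give
$\Con \U \cong \Con \T \cong \Con A \cong \Id S$, and we have proved the
following.

\begin{theorem}\label{representation}
{\rm (Representation Theorem)}
Let $S$ be a countable join-semilattice with $0$ and $1$ which has a local
cover. Then $\Id S$ is isomorphic to the lattice of extensions of a
one-sorted equational theory of finite type.
\end{theorem}

When $I$ has one element the hypothesis says just that $1$ is
join-irreducible. So that case is the theorem of Pigozzi and Tardos for
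countably many compact elements, with a theory of finite type. (I know their
manuscript only from the account in \cite{AN11}.) With three elements in $I$
the hypothesis is of a quite different complexity, as we shall now see.

\section{Lattices from trees}

\subsection{The lattice of a tree}

A {\em tree} is a non-empty set $\tau$ of finite sequences of natural
numbers, closed under initial segments. A {\em branch} is an infinite
sequence whose finite initial segments all lie in $\tau$. The lattice
$L_\tau$ will have two special atoms. When there is no branch, a shrinking
which keeps one of them has to keep the other. A branch lets us separate
them.

Call $p = 2^m(2n+1)$ the $n$th {\em child} of $m \geq 0$, and write $p^+$
for the next child of $m$. Every positive integer is a child in exactly one
way, and $m < p < p^+$. Let $C_m$ be the set of children of $m$, and put
$B_p = \bigcup_{m > p} C_m$. For positive integers write $q \preceq p$ when
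either $q \in B_p$, or $p$ and $q$ lie in the same $C_m$ and $q \geq p$.
Since $q \preceq p$ implies $q \geq p$ and so $B_q \subseteq B_p$, this is a
partial order. (It is a variant of Rado's order \cite{Rad54}, upside down.)
Each $B_p$ is a down-set, and the down-set generated by $p$ is
\begin{equation}\label{down}
\dn p = \{p\} \cup \dn p^+ \cup B_p .
\end{equation}

Define finite subsets $\tau_m$ of $\tau$ as follows. Let $\tau_0$ consist of
the empty sequence. If $p$ is the $n$th child of $m$, let $\tau_p$ consist
of the members of $\tau$ obtained by appending a number $\leq n$ to a member
of $\tau_m$. Call $p$ {\em dead} if $\tau_p$ is empty.

Now form a poset $Q$. It contains two disjoint copies $N_0,N_1$ of the
positive integers ordered by $\preceq$, and I write $N$ for their union. For
$p \in N$, the notations $p^+$ and $B_p$ and the word child refer to the
copy containing $p$. For each $p \in N$ there is a {\em key} $h_p$, and $H$
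is the set of keys. There are seven more elements, $w$ and
$r_\epsilon, s_\epsilon, a_\epsilon$ for $\epsilon = 0,1$. The $r_\epsilon$
and $s_\epsilon$ are minimal, and the rest of the order is given by
\[
\dn h_p = \{h_p\} \cup B_p, \qquad
\dn w = \{w\} \cup N \cup H, \qquad
\dn a_\epsilon = \{a_\epsilon, r_\epsilon, s_\epsilon\} \cup \dn w .
\]

\begin{definition}
A down-set $x$ of $Q$ is {\em closed} if it obeys the following rules, for
$\epsilon = 0,1$ and $p \in N_\epsilon$.
\begin{itemize}
\item[{\rm (C1)}] If $x$ contains two distinct keys, then
$N \cup H \subseteq x$.
\item[{\rm (C2)}] If $x$ contains $s_\epsilon$ and a child of $0$ in
$N_\epsilon$, then $r_\epsilon \in x$.
\item[{\rm (C3)}] If $x$ contains $h_p$, $p^+$ and a child of $p$, then
$p \in x$.
\item[{\rm (C4)}] If $p$ is dead and $x$ contains $h_p$, $p^+$ and
$r_{1-\epsilon}$, then $p \in x$.
\end{itemize}
The lattice $L_\tau$ consists of the closed sets ordered by inclusion.
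\end{definition}

Intersections of closed sets are closed, so $L_\tau$ is a complete lattice.
Write $\cl u$ for the least closed set containing $u$. By (\ref{down}),
applying one of the rules to a down-set gives a down-set. So the closure of
a down-set is reached just by applying rules. The empty set and all
principal down-sets are closed; for $\dn h_p$ note that $p^+ \notin B_p$.
The top of $L_\tau$ is $\dn a_0 \vee \dn a_1$.

\begin{proposition}\label{acc}
The lattice $L_\tau$ is countably infinite and has the ascending chain
condition, so that $L_\tau \cong \Id L_\tau$. A copy of it on the natural
numbers can be computed uniformly from $\tau$.
\end{proposition}
\pf A non-empty down-set of $N_\epsilon$ contains all but finitely many
$C_m$, and it meets each of the others in a final segment, possibly empty.
So these down-sets have finite descriptions and ascending chains of them
stop. A closed set contains no key, one key or all keys, and only seven
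elements remain. This gives the first assertion.

Inclusion can be read off from the descriptions. So can the closure of a
down-set, once we know, in case it has a single key $h_p$, whether $p$ is
dead. That depends on a finite part of $\tau$. So from $\tau$ we can list
the closed sets without repetition and compute their meets and joins. \done

\subsection{Trees with a branch}

\begin{proposition}\label{branch}
If $\tau$ has a branch then $L_\tau$ has a local cover.
\end{proposition}
\pf Fix a branch. Call a number $m \geq 0$ {\em good} if $\tau_m$ contains
an initial segment of it. Then $0$ is good and no good number is dead. All
but finitely many children of a good number are good. If $p > 0$ is good
then so is $p^+$, as $\tau_p \subseteq \tau_{p^+}$. Let $G$ be the set of
good elements of $N$. Take $I = \{0,1,*\}$ with $0 \wedge 1 = *$, and put
\[
Q_* = G \cup H \cup \{w\}, \qquad
Q_\epsilon = Q_* \cup N_{1-\epsilon} \cup
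\{r_\epsilon, s_\epsilon, a_\epsilon\}, \qquad
\pi_i x = \cl(x \cap Q_i).
\]

The main point is that $\pi_i$ preserves joins. Let $u$ be a down-set and
$z$ a closed set with $u \cap Q_i \subseteq z$. I check that this inclusion
survives the application of a rule to $u$. For (C1), the two keys lie in
$Q_i$ and so in $z$, whence $N \cup H \subseteq z$. For the other rules we
may suppose that the element added lies in $Q_i$. Note that if $u$ contains
a child of a good number, then it contains all the later children and so a
good one.
\begin{itemize}
\item If (C2) adds $r_\epsilon$, then $i = \epsilon$. So $z$ contains
$s_\epsilon$ and a good child of $0$ in $N_\epsilon$, and hence
$r_\epsilon$.
\item If a good $p$ is added, the rule used is (C3). Then $z$ contains
$h_p$, $p^+$ and a good child of $p$, and hence $p$.
\item If (C3) or (C4) adds some $p \in N_\epsilon$ which is not good, then
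$i = 1-\epsilon$. All the premises of the rule lie in $Q_i$ and so in $z$.
Hence $p \in z$.
\end{itemize}
Thus $\cl u \cap Q_i \subseteq z$. Taking $u = x \cup y$ and
$z = \pi_i x \vee \pi_i y$ gives $\pi_i(x \vee y) \leq \pi_i x \vee \pi_i y$.
The converse is clear, as is $\pi_i \emptyset = \emptyset$.

We have $\pi_i x \leq x$, and $\pi_0 x \vee \pi_1 x = x$ since
$Q_0 \cup Q_1 = Q$. The images of the top are $\dn a_0$, $\dn a_1$ and
$\dn w$. These are join-irreducible, because no rule adds $a_0$, $a_1$ or
$w$.

It remains to compute composites. Each $\pi_i$ is idempotent since
$\pi_i x \cap Q_i = x \cap Q_i$. As $\pi_* \leq \pi_i \leq {\rm id}$ for all
$i$, every composite $\pi_i\pi_j$ is at least $\pi_*$, with equality if $i$
or $j$ is $*$. By symmetry we need only show $\pi_0\pi_1 \leq \pi_*$. By the
ascending chain condition $\pi_1 x$ is a finite join of sets $\dn q$ with
$q \in x \cap Q_1$. So it suffices to check that
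$\dn q \cap Q_0 \subseteq \pi_* \dn q$ for $q \in Q_1$. If $q \in Q_*$, the
right hand side is $\dn q$. If $q \in N_0$, the left hand side lies in
$N_0 \cap Q_0 \subseteq G$. If $q$ is $r_1$ or $s_1$, it is empty. If
$q = a_1$, it lies in $\dn w = \pi_* \dn a_1$. \done

\subsection{Trees without a branch}

\begin{lemma}\label{together}
If $L_\tau$ has a shrinking $\phi$ with $\phi(\dn r_\epsilon) \neq \emptyset$
and $\phi(\dn r_{1-\epsilon}) = \emptyset$, then $\tau$ has a branch.
\end{lemma}
\pf By symmetry take $\epsilon = 0$, and work in $N_0$. Call $m \geq 0$
{\em active} if $\phi(\dn q)$ meets $C_m$ for every $q \in C_m$.

First, $0$ is active. For $q \in C_0$, rule (C2) gives
$\dn r_0 \leq \dn s_0 \vee \dn q$. Applying $\phi$, we find $r_0$ in the
closure of $\{s_0\} \cup \phi(\dn q)$. That down-set contains neither $r_0$
nor a key, so (C2) must apply to it. Hence $\phi(\dn q)$ meets $C_0$.

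Next I show that an active $m$ has a child which is active and not dead. As
$p$ runs along $C_m$, the sets $\phi(\dn p) \cap C_m$ are non-empty and
decrease. Their intersection is empty since $\phi(\dn p) \subseteq \dn p$.
So there are $p,p' \in C_m$ with
\[
p' \in \phi(\dn p), \qquad p' \notin \phi(\dn p^+).
\]
Let $y$ be $\dn q$ for any child $q$ of $p$, or let it be $\dn r_1$ if $p$
is dead. By (C3) or (C4) we have $\dn p \leq \dn p^+ \vee \dn h_p \vee y$.
Applying $\phi$, we find $p'$ in the closure of the down-set
\[
u = \phi(\dn p^+) \cup \dn h_p \cup \phi(y).
\]
Neither $\dn h_p$ nor $y$ meets $C_m$, since $m < p$. So $p' \notin u$, and
$u$ is not closed. Now $u$ has the single key $h_p$ and contains neither
$s_0$ nor $s_1$. Nor does it contain $r_1$, as
$\phi(\dn r_1) = \emptyset$. So the only rule which can fail is (C3) for
$p$, and $u$ contains a child of $p$. Neither $\dn p^+$ nor $\dn h_p$ meets
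$C_p$. Hence $\phi(y)$ meets $C_p$. This is impossible for $y = \dn r_1$, so
$p$ is not dead. For the other choices of $y$ it says that $p$ is active.

We get a sequence $0 = p_0, p_1, p_2, \dots$, each a child of the one
before, with every $\tau_{p_n}$ finite and non-empty. Every member of
$\tau_{p_{n+1}}$ extends a member of $\tau_{p_n}$ by one term. K\"onig's
Lemma gives a branch. \done

\begin{proposition}\label{nobranch}
If $\tau$ has no branch then $L_\tau$ is not representable.
\end{proposition}
\pf Otherwise apply Proposition \ref{contraction} to $\dn a_0$ and
$\dn a_1$. Take the least $k$ for which one of the sets
$\phi_k(\dn r_\epsilon)$ is non-empty. Then $k \geq 1$, and by Lemma
\ref{together} both are non-empty. So for both values of $\epsilon$ we have
\[
r_\epsilon \in \phi_k(\dn r_\epsilon) \subseteq
\phi_{k-1}(\dn r_\epsilon) \vee c_k = c_k .
\]
But neither $\dn a_0$ nor $\dn a_1$ contains both $r_0$ and $r_1$. \done

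\subsection{The Main Theorem}

The trees form a Polish space, and so do the join-semilattices with zero
whose underlying set is the natural numbers. The latter are the codes for
infinite algebraic lattices with countably many compact elements. I use two
classical facts. The set of trees with a branch is complete analytic, and
hence not coanalytic \cite[27.A]{Kec95}. The models on the natural numbers
of a sentence of $L_{\omega_1\omega}$ form a Borel set \cite[16.C]{Kec95}.

\begin{theorem}\label{main}
{\rm (Main Theorem)}
For a tree $\tau$ the following are equivalent.
\begin{itemize}
\item[{\rm (1)}] $\tau$ has a branch.
\item[{\rm (2)}] $L_\tau$ is represented by a theory of finite type.
\item[{\rm (3)}] $L_\tau$ is representable.
\end{itemize}
The set of semilattices $S$ on the natural numbers for which $\Id S$ is
representable is complete analytic. So is the set of those for which $\Id S$
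is represented by a theory of finite type.
\end{theorem}
\pf Propositions \ref{acc} and \ref{branch} with Theorem
\ref{representation} show that (1) implies (2). Evidently (2) implies (3),
and (3) implies (1) by Proposition \ref{nobranch}. By Proposition \ref{acc}
the map $\tau \mapsto L_\tau$ is continuous, so it reduces the set of trees
with a branch to each of our two sets.

We must see that these are analytic. Suppose that $\Id S \cong \Con \T$ with
$S$ countable. Choose a finite generating set of equations for each compact
congruence. Derivations are finite, so by closing off in countably many
steps we get a countable subtheory $\T'$ with two properties. It contains
the chosen equations; and if an equation of $\T'$ follows in $\T$ from
finitely many equations of $\T'$, then it follows from them in $\T'$. Then
$\T$ and $\T'$ have isomorphic semilattices of compact congruences. So
$\Id S$ is representable just when there exist a countable theory, and a map
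from $S$ to finite sets of its equations, which induces an order isomorphism
onto the compact congruences. The condition on these data is arithmetical,
and it remains so if we ask for finite type. So both sets are analytic.
\done

\begin{corollary}\label{nodescription}
No coanalytic property of countable lattices holds of all the $L_\tau$
represented by theories of finite type and fails of all the $L_\tau$ which
are not representable. In particular, even among countable algebraic
lattices with the ascending chain condition, the lattices of equational
theories are not characterized by a set of first order sentences, by a
sentence of $L_{\omega_1\omega}$, by a universal second order sentence, or
by a countable list of forbidden countable sublattices.
\end{corollary}
\pf Such a property would make the set of trees with a branch coanalytic.
The first two kinds of condition listed are Borel. The other two put a
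universal quantifier over relations or functions in front of a Borel
condition, and so are coanalytic. \done

\section{Conclusions and Prospects}

The laws found in \cite{Lam86,Ern88,Lam91} suggested that a long enough list
of such laws might answer the question of Birkhoff and Mal'cev. Corollary
\ref{nodescription} rules that out. Any countable list of necessary
conditions which are Borel on countable lattices is satisfied by some
$L_\tau$ which is not representable. For lattices with countably many
compact elements, the descriptions in \cite{Nur08} and \cite{BS20} already
have the least possible logical complexity.

Restricted forms of the question keep their interest. My examples depend on
infinite descending chains, and say nothing about finite lattices. Is
representability of a finite lattice decidable? Does the Main Theorem hold
for modular lattices? Lattices of quasi-equational theories obey stronger
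laws than those considered here \cite{AN11}, and a corresponding theorem for
them would need different examples.

The method also raises a question about the $\lambda$-calculus. I have used
semi-closed structure only for finitely many operations at a time, and so
have avoided the fixed points which come with the full structure.
Proposition \ref{contraction} holds, with the same proof, for the lattice of
quotients of a $\lambda$-theory in Hyland's sense. I do not know whether
every lattice in the Representation Theorem is such a lattice of quotients.
If so, then the lattices of quotients of $\lambda$-theories are at least as
hard to describe as the lattices of equational theories.

\end{document}
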